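\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black,urlcolor=black]{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\VV}{\mathbf{V}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\ls}[1]{(\!(#1)\!)}
\newcommand{\ps}[1]{[\![#1]\!]}
\newcommand{\qbinom}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Frac}{Frac}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
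\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Quantum Schubert problems over local and finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Schubert problems counting subbundles of a vector bundle on a curve can be posed so that all of their solutions are rational, over any local field and over any sufficiently large finite field.  These problems include the quantum Schubert calculus of Grassmannians and the enumeration of maximal subbundles.  For three-point Gromov-Witten invariants, we give explicit flags for which every solution is defined over $\ZZ\ls{q}$.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Let $X=Gr(k,n)$ be the Grassmannian of $k$-planes in an $n$-dimensional vector space, with $0<k<n$.  A complete flag $F$ and a subset $I=\{i_1<\cdots<i_k\}$ of $[n]=\{1,\ldots,n\}$ determine a \emph{Schubert variety}
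\[
  \Omega_I(F)=\{E\in X : \dim(E\cap F_{i_r})\geq r \text{ for } 1\leq r\leq k\},
\]
whose codimension is $\codim I=k(n-k)-\sum_r(i_r-r)$.  Over $\CC$, general Schubert varieties whose codimensions add up to $\dim X$ meet transversally \cite{kleiman}.  Over another field, one can ask for flags such that the intersection is transverse and all of its points are rational.  (For $\RR$, this is a case of a question of Fulton \cite{fulton}.)  Vakil showed that such flags exist:

\begin{theorem}[{\cite{vakil}}]\label{t:vakil}
Suppose $\sum_j\codim I_j=\dim X$, and let $K$ be $\RR$ or a sufficiently large finite field.  Then there are flags over $K$ for which $\bigcap_j\Omega_{I_j}(F^j)$ is a finite set of reduced $K$-points.
\end{theorem}

The same question arises in quantum Schubert calculus, where subspaces are replaced by subbundles.  Fix $n\geq2$, integers $g,s\geq 0$, and an integer $e$.  A \emph{flagged bundle} $\VV$ over a ring $R$ consists of a smooth projective curve $C$ over $R$ with geometrically connected fibers of genus $g$, disjoint sections $p_1,\ldots,p_s$, a vector bundle $V$ on $C$ of rank $n$ and degree $e$, and a complete flag $F^j$ in each $V_{p_j}$.  Given a \emph{type} $\alpha=(k,d;I_1,\ldots,I_s)$, let $M_\alpha(\VV)$ be the $R$-scheme of subbundles $S\subset V$ of rank $k$ and degree $-d$ with $S_{p_j}\in\Omega_{I_j}(F^j)$ for all $j$.  Its expected dimension is
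\[
  \delta(\alpha)=nd+ke+k(n-k)(1-g)-\sum_j\codim I_j .
\]
When $\delta(\alpha)=0$, we call $\alpha$ a \emph{Schubert problem}.  There are finitely many of these.  For a general complex flagged bundle, $M_\alpha(\VV)$ is then finite and reduced, and we write $N_\alpha$ for its cardinality.

\begin{definition}
A Schubert problem $\alpha$ \textbf{splits} on $\VV$ if $M_\alpha(\VV)$ is a disjoint union of $N_\alpha$ copies of $\Spec R$.
\end{definition}

When $V$ is the trivial bundle on $\PP^1$, the points of $M_\alpha(\VV)$ are the maps $f\colon\PP^1\to X$ of degree $d$ with $f(p_j)\in\Omega_{I_j}(F^j)$, and the numbers $N_\alpha$ are the Gromov-Witten invariants that describe products in the small quantum cohomology of $X$ \cite{bertram}.  Sottile showed that these problems can be made to split over $\RR$ when every condition has codimension one \cite{sottile}.  Belkale proved transversality for arbitrary conditions, over an algebraically closed field of any characteristic \cite{belkale}.  For $s=3$, each problem is equivalent to a classical one on a two-step flag variety \cite{bkt}, where Coskun's degenerations \cite{coskun} are available.  At the other extreme, when $s=0$ the solutions are the \emph{maximal subbundles} of a general bundle, which were counted by Holla \cite{holla}.

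Following \cite{pop}, a field $K$ is \emph{large} if every scheme of finite type over $K$ that has a $K\ls{t}$-point has a $K$-point.  A field which is complete for a nontrivial absolute value is large, so this class contains $\RR$, $\QQ_p$, and $\FF_p\ls{t}$.  It also contains every pseudo-algebraically closed field.

Our main result extends Theorem~\ref{t:vakil} to all degrees and all genera:

\begin{theorem}\label{t:main}
Let $K$ be a large field, or a finite field whose cardinality exceeds a bound depending only on $n,g,s,e$.  Then there is a flagged bundle over $K$ on which every Schubert problem splits.  When $g=e=0$, the underlying bundle may be taken to be the trivial bundle on $\PP^1$.
\end{theorem}

There is no restriction on the characteristic or the residue characteristic, and one flagged bundle serves for all $k$, $d$, and $I_1,\ldots,I_s$ at once.

For three-point invariants, the flags can be written down.  Identify the ambient space with the polynomials in $x$ of degree less than $n$.  Let $q$ be a parameter, set $P_r=(1+x)(1+qx)\cdots(1+q^{r-1}x)$, and define
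\begin{equation}\label{eq:flags}
\begin{gathered}
  F_k=\{f:\deg f<k\},\qquad G_k=\{f: x^{n-k}\text{ divides } f\},\\
  H_k=\{f: P_{n-k}\text{ divides } f\}.
\end{gathered}
\end{equation}

\begin{theorem}\label{t:three}
Place the flags \eqref{eq:flags} at the points $0,1,\infty$ of the trivial bundle on $\PP^1$.  Over the ring $\ZZ\ls{q}$, every Schubert problem splits on this flagged bundle.
\end{theorem}

For example, with $q=p$ these are flags over $\QQ$, and all the curves counted by all the three-point invariants are defined over $\QQ_p$.  Since algebraic Laurent series converge, the curves are all real when $q$ is a sufficiently small nonzero real number.

Both theorems are proved in \S\ref{s:rational}.  The idea is to deduce rationality from transversality: if an intersection is transverse in every characteristic at once, its solutions form a finite \'etale cover of the base, and $\Spec\ZZ\ls{q}$ has no nontrivial covers.  A failure of transversality produces a Higgs field whose square is zero, and the main step is to show that the flags \eqref{eq:flags} admit no such field (Proposition~\ref{p:three}).  No Littlewood-Richardson rule is used, so the case $d=0$ also gives a short proof of Theorem~\ref{t:vakil}.

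\begin{remark}
In all of these problems the curve and its marked points are fixed.  We make no claim about invariants for which the marked points move, or about flag varieties other than Grassmannians.
\end{remark}

\section{Setup}\label{s:setup}

All rings are noetherian.  A marked point carrying the condition of codimension zero has no effect on $M_\alpha(\VV)$, so we may assume $s\geq3$.  For a complete flag $F$, let $\bb(F)$ be the space of endomorphisms preserving each $F_i$, and let $\nn(F)$ be the space of those mapping each $F_i$ into $F_{i-1}$.  In any characteristic, $\nn(F)$ is the annihilator of $\bb(F)$ under the trace pairing.

\subsection{Higgs fields}

Let $\VV$ be a flagged bundle over a field, and let $D=p_1+\cdots+p_s$.  A \textbf{Higgs field} on $\VV$ is a section $\varphi$ of $\sEnd(V)\otimes\omega_C(D)$ whose residue at $p_j$ lies in $\nn(F^j)$, for each $j$.  We say that a flagged bundle over a ring is \textbf{firm} if none of its geometric fibers has a nonzero Higgs field with $\varphi^2=0$.  This is a weakening of \emph{very stability} \cite{laumon}, which excludes all nonzero nilpotent fields.  We use the same terms when $C$ has nodes away from the marked points, taking $\omega_C$ to be the dualizing sheaf.

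\begin{lemma}\label{l:open}
For a flagged bundle over $R$, possibly on a nodal curve, the points of $\Spec R$ with firm fiber form an open set.
\end{lemma}

\begin{proof}
The Higgs fields are the sections of a vector bundle on $C$ whose formation commutes with base change.  They are therefore parametrized by a cone $\Spec\Sym\mathcal{Q}$, for a finite $R$-module $\mathcal{Q}$ \cite[7.7.6]{ega}.  The equation $\varphi^2=0$ defines a closed subcone.  Its projectivization is proper over $R$, and the image of this in $\Spec R$ is the complement of the set in question.
\end{proof}

\subsection{Subbundles}

The next proposition combines two familiar arguments: the smoothness of spaces of subbundles of a general bundle, as in \cite{laumon,holla}, and an estimate on the boundary of the Quot scheme, as in \cite{bertram}.

\begin{proposition}\label{p:etale}
Let $\VV$ be a firm flagged bundle on a smooth curve over $R$, and let $\alpha$ be a Schubert problem.  Then $M_\alpha(\VV)$ is finite and \'etale over $R$.
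\end{proposition}

\begin{proof}
Consider a subbundle $S\subset V$ of rank $k$ on a geometric fiber, with quotient $Q$.  Let $\beta$ be the type which records the degree of $S$ and the Schubert \emph{cells} containing the fibers $S_{p_j}$.  The tangent space $T_j\subseteq\Hom(S_{p_j},Q_{p_j})$ to the $j$th cell is the image of $\bb(F^j)$.  Define $\Kk$ by the exact sequence
\begin{equation}\label{eq:K}
  0\to\Kk\to\sHom(S,Q)\to\bigoplus_j\Hom(S_{p_j},Q_{p_j})/T_j\to0 .
\end{equation}
By Riemann-Roch, $\chi(\Kk)=\delta(\beta)$.  By Serre duality, $H^1(\Kk)^*$ is the space of sections of $\sHom(Q,S)\otimes\omega_C(D)$ whose residues annihilate the spaces $T_j$.  Composing with $V\to Q$ and $S\to V$ turns such a section into a Higgs field of square zero.  Hence
\begin{equation}\label{eq:nonneg}
  H^1(\Kk)=0\qquad\text{and}\qquad\delta(\beta)=\dim H^0(\Kk)\geq0 .
\end{equation}

Now suppose $S$ is a point of $M_\alpha(\VV)$.  Then $\delta(\beta)\leq\delta(\alpha)=0$, with equality only if $\beta=\alpha$.  So $\beta=\alpha$, and $\Kk$ has no cohomology.  From \eqref{eq:K} we get $H^1(\sHom(S,Q))=0$, so the Quot scheme is smooth over $R$ at $S$.  Its relative tangent space $H^0(\sHom(S,Q))$ maps isomorphically onto the sum of the normal spaces to the cells.  Therefore $M_\alpha(\VV)$ is \'etale over $R$.

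Since $M_\alpha(\VV)$ is quasiprojective, it remains to check the valuative criterion for properness.  A point over the fraction field of a discrete valuation ring extends to a point of the Quot scheme, that is, to a locally free subsheaf $S\subset V$ with flat quotient.  Writing $I_j=\{i_1<\cdots<i_k\}$, the map $S_{p_j}\to V_{p_j}/F^j_{i_r}$ has rank at most $k-r$ at the generic point, and so also at the closed point.

On the geometric closed fiber, let $S'$ be the saturation of $S$, and let $\beta=(k,d-\ell;I'_1,\ldots,I'_s)$ be its type as above.  Here $\ell$ is the length of $S'/S$.  Let $\ell_j$ be the dimension of the kernel of $S_{p_j}\to S'_{p_j}$, so $\sum_j\ell_j\leq\ell$.  We have $\dim(S'_{p_j}\cap F^j_{i_r})\geq r-\ell_j$, so the elements of $I'_j$ satisfy $i'_{r-\ell_j}\leq i_r$ for $r>\ell_j$.  The remaining $\ell_j$ elements of $I'_j$ are at most $n$, and the remaining elements of $I_j$ are at least $1$.  Thus $\codim I'_j\geq\codim I_j-(n-1)\ell_j$, and
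\[
  \delta(\beta)\leq\delta(\alpha)-n\ell+(n-1)\ell=-\ell .
\]
By \eqref{eq:nonneg}, $\ell=0$.  So the limit is a subbundle, and it lies in $M_\alpha(\VV)$.
\end{proof}

\section{Three flags}\label{s:three}

In this section, $K$ is an algebraically closed field equipped with a ring homomorphism $\ZZ\ls{q}\to K$, and $F,G,H$ are the flags \eqref{eq:flags} in $V=K[x]_{<n}$.  We will prove the following.

\begin{proposition}\label{p:three}
Suppose $a\in\nn(F)$, $b\in\nn(G)$, and $c\in\nn(H)$ satisfy
\begin{equation}\label{eq:abc}
  a+b+c=0\qquad\text{and}\qquad a^2=b^2=c^2=0 .
\end{equation}
Then $a=b=c=0$.
\end{proposition}

First observe that $K$ has a nonarchimedean absolute value with $0<|q|<1$.  If $q$ is transcendental over the prime field, use the $q$-adic absolute value.  Otherwise, note that $q^{-1}\in K$ is not integral over $\ZZ$, because every element of $1+q\ZZ[q]$ is a unit in $\ZZ\ls{q}$.  So $q$ generates a number field, which has a finite place with $|q|<1$.  In either case the absolute value extends to $K$.  We fix such an extension; its residue field $\kappa$ is algebraically closed.

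Let $u$ be the lower unitriangular $n\times n$ matrix with entries
\[
  u_{ij}=q^{\binom{i-j}{2}}\qbinom{n-j}{i-j}\qquad(i\geq j),
\]
where the brackets denote Gaussian binomial coefficients.  These lie in $1+q\ZZ[q]$, so $|u_{ij}|=|q|^{\binom{i-j}{2}}$.  To a basis $v_1,\ldots,v_n$ we associate the triple of flags whose $k$-dimensional members are
\[
  \langle v_1,\ldots,v_k\rangle,\qquad\langle v_{n-k+1},\ldots,v_n\rangle,\qquad\langle h_1,\ldots,h_k\rangle,
\]
where $h_j=\sum_i u_{ij}v_i$.  A triple obtained in this way will be called \textbf{standard}.

\begin{lemma}\label{l:rotate}
The triples $(F,G,H)$, $(H,F,G)$, and $(G,H,F)$ are standard.  In particular, the three flags are pairwise opposite.
\end{lemma}

\begin{proof}
The $q$-binomial theorem and its inversion read
\[
  P_r=\sum_{l=0}^r q^{\binom l2}\qbinom rl x^l,\qquad
  q^{\binom r2}x^r=\sum_{l=0}^r(-1)^{r-l}q^{\binom{r-l}{2}}\qbinom rl P_l .
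\]
Taking $v_i=x^{i-1}$, the first formula gives $h_j=x^{j-1}P_{n-j}$, and the associated triple is $(F,G,H)$.  Taking $v_i=(-1)^iP_{n-i}$, the second gives $h_j=(-1)^jq^{\binom{n-j}{2}}x^{n-j}$, and the associated triple is $(H,F,G)$.  The automorphism carrying the first basis to the second therefore permutes the flags cyclically, and applying it again shows that $(G,H,F)$ is standard.
\end{proof}

Cyclically symmetric triples of this kind also arise from representations of $U_q(\mathfrak{sl}_2)$; see \cite{terwilliger}.

By a \emph{flag minor} of a matrix, we mean a minor on rows $I=\{i_1<\cdots<i_k\}$ and columns $[k]$.  The next lemma says that $u$ lies in the region where flag minors are approximated by their diagonal terms, as in the Gelfand-Tsetlin degeneration \cite{km}.

\begin{lemma}\label{l:diagonal}
Let $L$ be a lower triangular matrix over a valued extension of $K$, with $|L_{ij}|=|u_{ij}|$ for all $i\geq j$.  In each flag minor of $L$, the term $L_{i_1,1}\cdots L_{i_k,k}$ has strictly larger absolute value than any other term.
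\end{lemma}

\begin{proof}
This term is nonzero, since $i_j\geq j$.  We have $\binom{i-j}{2}=\binom i2+\binom{j+1}{2}-ij$.  So the term indexed by a permutation $\sigma$ is either zero, or has absolute value $|q|^{N-\sum_j j\,i_{\sigma(j)}}$, with $N$ independent of $\sigma$.  The sum $\sum_j j\,i_{\sigma(j)}$ attains its maximum only at the identity.
\end{proof}

Now let $a,b,c$ be as in Proposition~\ref{p:three}.  Expanding $c^2=0$ gives $ab=-ba$, and it follows that
\[
  m:=ab=bc=ca=-ac .
\]
The product of $m$ with any of $a,b,c$, in either order, is zero, and $m^2=0$.  Let $t$ and $y$ be indeterminates, and set $\gamma=1+tb+ym$.  These relations give
\begin{equation}\label{eq:factor}
  \gamma=(1+tb)(1+ym)\qquad\text{and}\qquad(1+ta)\,\gamma\,(1+tc)=1+(y+t^2)m .
\end{equation}

For opposite flags $E,E'$ and an endomorphism $\xi$, let $D^{E,E'}_k(\xi)$ be the determinant of the composition
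\[
  E'_k\xrightarrow{\ \xi\ }V\to V/E_{n-k}\cong E'_k .
\]
It is unchanged when $\xi$ is multiplied on the left by an element of $1+\nn(E)$, or on the right by an element of $1+\nn(E')$.  Write $D^{E,E'}_k(1+ym)=1+\sum_{r\geq1}d_{k,r}\,y^r$, and define
\[
  \mu(E,E')=\max_{k,r}|d_{k,r}|^{1/r}.
\]
The operator $1+ym$ has determinant $1$ and inverse $1-ym$.  Jacobi's formula for complementary minors therefore gives $D^{E,E'}_k(1+ym)=D^{E',E}_{n-k}(1-ym)$, so
\begin{equation}\label{eq:sym}
  \mu(E,E')=\mu(E',E).
\end{equation}

\begin{lemma}\label{l:ineq}
If $b\neq0$, then $\mu(F,H)<\mu(G,H)$.
\end{lemma}

\begin{proof}
We will use only the fact that $(F,G,H)$ is standard.  In a corresponding basis, $H$ is spanned by the columns of $u$, and $b$ is strictly lower triangular.  The flag minors of $u$ are nonzero by Lemma~\ref{l:diagonal}.  Let $\Delta_I\in K[t,y]$ be the flag minor of $\gamma u$ on rows $I$, divided by that of $u$.  Each $\Delta_I$ has constant term $1$, and we put $\Delta_\emptyset=1$.

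Three families of these polynomials are easy to describe.  Write $[k]^*=\{n-k+1,\ldots,n\}$.  From \eqref{eq:factor}, we have
\begin{equation}\label{eq:extreme}
\begin{aligned}
  \Delta_{[k]}&=D_k^{G,H}(\gamma)=D_k^{G,H}(1+ym),\\
  \Delta_{[k]^*}&=D_k^{F,H}(\gamma)=D_k^{F,H}(1+(y+t^2)m).
\end{aligned}
\end{equation}
For $i\geq j$, write $\Delta_{ij}=\Delta_{[j-1]\cup\{i\}}$.  Since $(1+tb)u$ is lower unitriangular,
\begin{equation}\label{eq:linear}
  \Delta_{ij}(t,0)=1+t\,(bu)_{ij}/u_{ij}.
\end{equation}
As $b\neq0$, this shows that some $\Delta_I$ is nonconstant.

Multiplying $a,b,c$ by a scalar $\rho\in K^*$ multiplies the coefficient of $t^ly^r$ in $\Delta_I$ by $\rho^{l+2r}$, and multiplies both sides of the desired inequality by $|\rho|^2$.  The value group of $K$ is divisible, so we may choose $\rho$ to make the largest absolute value of a nonconstant coefficient, among all the $\Delta_I$, equal to $1$.  The polynomials then have reductions $\bar\Delta_I\in\kappa[t,y]$, and \emph{at least one of these is nonconstant}.

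Give $K(t,y)$ the Gauss norm, so its residue field is $\kappa(t,y)$ and every $\Delta_I$ has absolute value $1$.  Multiplying $\gamma u$ on the right by an upper unitriangular matrix, we obtain a lower triangular matrix $L$ with the same flag minors.  Its entries are $L_{ij}=u_{ij}\Delta_{ij}/\Delta_{[j-1]}$, so $|L_{ij}|=|u_{ij}|$.  Applying Lemma~\ref{l:diagonal} to both $L$ and $u$, we find
\begin{equation}\label{eq:toric}
  \bar\Delta_I=w_{i_1,1}\cdots w_{i_k,k},\qquad\text{where }w_{ij}=\bar\Delta_{ij}/\bar\Delta_{[j-1]} .
\end{equation}

We claim that each irreducible factor $\pi$ of $\bar\Delta_{ij}$ divides some $\bar\Delta_{[k]}$ or some $\bar\Delta_{[k]^*}$.  Indeed, if $\pi$ divides no $\bar\Delta_{[k]}$, then all the functions $w_{i'j'}$ are regular along $\pi$, and $w_{ij}$ vanishes there.  For $k=n-i+j$, the function $w_{ij}$ occurs in the product \eqref{eq:toric} for $I=[k]^*$.  So $\pi$ divides $\bar\Delta_{[k]^*}$, as claimed.

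By \eqref{eq:extreme}, every such factor is a scalar multiple of $y-\lambda$ or of $y+t^2-\lambda$, for some $\lambda\in\kappa$.  Thus $\bar\Delta_{ij}$ lies in $\kappa[t^2,y]$.  On the other hand, $\bar\Delta_{ij}(t,0)$ has degree at most one, by \eqref{eq:linear}.  It follows that $\bar\Delta_{ij}(t,0)=1$.  Since $\bar\Delta_{[j-1]}(t,0)=1$ as well, \eqref{eq:toric} gives $\bar\Delta_{[k]^*}(t,0)=1$.  But $\bar\Delta_{[k]^*}$ is a polynomial in $y+t^2$, so it is identically $1$.  This holds for every $k$, which means $\mu(F,H)<1$.

If also $\mu(G,H)<1$, then every $\bar\Delta_{[k]}$ equals $1$.  The claim then shows that every $\bar\Delta_{ij}$ equals $1$, and by \eqref{eq:toric} so does every $\bar\Delta_I$.  This contradicts the choice of $\rho$.  Hence $\mu(G,H)\geq1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:three}]
If one of $a,b,c$ is zero, then so are the others, since $\nn(E)\cap\nn(E')=0$ for opposite flags.  Suppose all three are nonzero.  The equations \eqref{eq:abc} and the operator $m$ are invariant under cyclic permutations of $a,b,c$.  By Lemma~\ref{l:rotate}, we may therefore apply Lemma~\ref{l:ineq} to each of the three standard triples.  Together with \eqref{eq:sym}, this gives
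\[
  \mu(F,H)<\mu(G,H)<\mu(F,G)<\mu(F,H),
\]
which is absurd.
\end{proof}

\section{Gluing}\label{s:glue}

Consider the rings of iterated Laurent series
\[
  A_1=\ZZ\ls{q},\qquad A_2=A_1\ls{\eps},\qquad A_3=A_2\ls{\tau}.
\]
We will build a flagged bundle from copies of the triple \eqref{eq:flags}, using $\eps$ to glue the bundles and $\tau$ to smooth the curve.

\begin{proposition}\label{p:firm}
For any $n,g,e$ and any $s\geq3$, there is a firm flagged bundle on a smooth curve over $A_3$.
\end{proposition}

\begin{proof}
Assume first that $e=0$.  Choose a connected trivalent graph without loops, having $s$ legs and first Betti number $g$.  (For instance, insert $g$ double edges along one leg of a trivalent tree.)  For each vertex, take the trivial bundle on $\PP^1$ over $A_1$, with the flags \eqref{eq:flags} at $0,1,\infty$, and match these points with the three half-edges.

An edge determines two such flags.  Choose bases $f_1,\ldots,f_n$ and $f'_1,\ldots,f'_n$ over $A_1$ whose initial segments span them.  Identify the two points, and identify the fibers by
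\[
  f_i\mapsto\eps^{-i}f'_{i^*},\qquad\text{where }i^*=n+1-i .
\]
The result is a flagged bundle $\VV_0$ on a nodal curve over $A_2$, whose marked points correspond to the legs.

We show that $\VV_0$ is firm.  A Higgs field on a geometric fiber is determined by its residues at the half-edges.  These sum to zero at each vertex, and the residue at a leg preserves the flag there.  At an edge, the matrices $\xi,\xi'$ of the two residues satisfy
\begin{equation}\label{eq:edge}
  \xi_{ij}=-\eps^{i-j}\xi'_{i^*j^*}\quad(i\geq j),\qquad
  \xi'_{i^*j^*}=-\eps^{j-i}\xi_{ij}\quad(i<j).
\end{equation}
If the field has square zero, so does each residue.  All of these conditions are homogeneous equations with coefficients in $A_1\ps{\eps}$, so they define a closed subscheme $Z$ of a projective space over that ring.  When $\eps=0$, the equations \eqref{eq:edge} force $\xi$ and $\xi'$ to be upper triangular.  Every residue then preserves its flag and has square zero, so it lies in the corresponding space $\nn$.  Proposition~\ref{p:three}, applied at each vertex, shows that all the residues vanish.  Thus the image of $Z$ in $\Spec A_1\ps{\eps}$ is a closed set which misses the locus $\eps=0$.  Every maximal ideal contains $\eps$, so $Z$ is empty.

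Next we smooth the nodes by the usual plumbing construction, as in \cite{in}.  At each half-edge, choose a coordinate on $\PP^1$ which vanishes at that point and takes the values $1$ and $\infty$ at the other two.  A node with coordinates $z,z'$ has the affine neighborhood given by $zz'=0$, with $1-z$ and $1-z'$ inverted.  Over $A_2[\tau]/(\tau^r)$, replace this equation by $zz'=\tau$.  Since $\tau$ is nilpotent, the open sets where $z$ or $z'$ is invertible are disjoint constant copies of $\PP^1\smallsetminus\{0,1,\infty\}$.  So these charts glue to one another, and to constant charts around the marked points, just as they did before.  The bundle is trivial on each chart, with constant transition matrices, so it extends along with its flags.

The sheaf $\omega(D)$ is ample on the nodal curve.  By Grothendieck's existence theorem \cite[5.1.4, 5.4.5]{ega}, the formal family therefore comes from a flagged bundle on a flat projective curve over $A_2\ps{\tau}$.  The charts show that the singular locus of this curve is annihilated by $\tau$, so the curve is smooth over $A_3$.  By flatness and semicontinuity, its geometric fibers are connected of genus $g$, and the bundle has degree $0$.  The firm locus is open by Lemma~\ref{l:open} and contains the locus $\tau=0$, so it is all of $\Spec A_2\ps{\tau}$.  This settles the case $e=0$.

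In general, write $e=nl-r$ with $0\leq r<n$, and start with a firm flagged bundle of degree $0$ with $s+1$ marked points.  Let $p$ be the last point, with flag $E$, and let $V'$ be the kernel of $V\to V_p/E_{n-r}$.  Regard $V'$ as a flagged bundle with $s$ marked points, and let $\varphi$ be a Higgs field on one of its geometric fibers.  In terms of a local coordinate $z$ at $p$, we have $zV\subseteq V'$, so $z\varphi(V)\subseteq V'\,dz$ and $z\varphi(V')\subseteq zV\,dz$.  As a field on $V$, then, $\varphi$ has at most a simple pole at $p$, and its residue maps $V_p$ into $E_{n-r}$ and kills $E_{n-r}$.  So $\varphi$ is a Higgs field on the original bundle.  It follows that $V'$ is firm, and so is $V'\otimes\Oo(lp)$, which has degree $e$.
\end{proof}

\section{Rationality}\label{s:rational}

We will need the following consequence of Minkowski's theorem.  It is well known for $A_1$, and we include a proof that covers the other two rings.

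\begin{lemma}\label{l:simply}
Every finite \'etale cover of $\Spec A_i$, for $i=1,2,3$, is a disjoint union of copies of $\Spec A_i$.
\end{lemma}

\begin{proof}
Let $A$ be a regular domain of characteristic zero in which no prime number is invertible, and suppose all finite \'etale covers of $\Spec A$ are trivial.  The ring $\ZZ$ has these properties by Minkowski's theorem, so it suffices to show that they pass to $A\ls{t}$.  Only the last one requires an argument.

Let $B$ be a connected finite \'etale algebra of degree $r$ over $A\ls{t}$.  It is a normal domain; write $L$ for its fraction field, and $L_0$ for that of $A\ls{t}$.  Let $N$ be a common multiple of the ramification indices of $L$ along $t=0$, and let $z^N=t$.  This divisor has residue characteristic zero.  By Abhyankar's lemma, the normalization of $A\ps{z}$ in $B\otimes_{A\ls{t}}A\ls{z}$ is therefore \'etale in codimension one, and by purity of the branch locus it is \'etale everywhere; see \cite[X.3]{sga}.  Finite \'etale covers of $A\ps{z}$ correspond to those of $A$, so this cover is trivial.  Hence $B$ embeds in $A\ls{z}$, and $L_0\subseteq L\subseteq L_0(z)$.

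The norm of $z$ from $L_0(z)$ to $L$ is $\zeta z^{N/r}$, for a root of unity $\zeta$.  This root of unity lies in $(\Frac A)\ls{z}$, so it lies in $\Frac A$.  Thus $L$ contains $z^{N/r}=t^{1/r}$, and comparing degrees gives $L=L_0(t^{1/r})$.  Since $B$ is normal, $B=A\ls{t^{1/r}}$.  This algebra is \'etale only if $r$ is invertible in $A\ls{t}$, so $r=1$.
\end{proof}

Theorems~\ref{t:main} and \ref{t:three} will both follow from a statement over these rings.

\begin{theorem}\label{t:split}
On a firm flagged bundle on a smooth curve over $A_1$ or $A_3$, every Schubert problem splits.  In particular, for any $n,g,s,e$, there is a flagged bundle over $\ZZ\ls{q}\ls{\eps}\ls{\tau}$ on which every Schubert problem splits.
\end{theorem}

\begin{proof}
By Proposition~\ref{p:etale} and Lemma~\ref{l:simply}, each $M_\alpha(\VV)$ is a finite disjoint union of copies of the base.  We must check that there are $N_\alpha$ of them.

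The moduli stack $\mathcal{M}_{g,s}$ is smooth over $\ZZ$ with geometrically irreducible fibers \cite{dm}, and the stack of bundles of given rank and degree on a smooth curve is smooth and connected.  So the stack of flagged bundles is smooth over $\ZZ$ with geometrically irreducible fibers, and in particular it is irreducible.  The firm ones form an open substack by Lemma~\ref{l:open}, and it is nonempty by Proposition~\ref{p:firm}.  This substack is therefore connected, and contains the general complex flagged bundle.  Over it the schemes $M_\alpha$ form a finite \'etale cover, whose degree is constant, and so equal to $N_\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:three}]
A Higgs field on the trivial bundle on $\PP^1$ with three marked points is determined by its residues $a,b,c$, and these sum to zero.  If the field has square zero, they satisfy \eqref{eq:abc}.  So the flagged bundle is firm over $A_1$ by Proposition~\ref{p:three}, and Theorem~\ref{t:split} applies.
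\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Take a firm flagged bundle $\VV$ over $A_3$.  There are finitely many Schubert problems, so $\VV$ and the splittings provided by Theorem~\ref{t:split} are defined over a finitely generated subring $R\subset A_3$.  The ideal of the non-firm locus in $\Spec R$ generates the unit ideal of $A_3$, so after enlarging $R$ we may assume that $\VV$ is firm over $R$.  It now suffices to find a homomorphism $R\to K$.

For any field $K$, there is a homomorphism
\[
  R\subset A_3\to K\ls{q}\ls{\eps}\ls{\tau}.
\]
The fields $K\ls{q}\ls{\eps}$ and $K\ls{q}$ are complete, hence large.  If $K$ is large as well, three applications of the definition give a homomorphism $R\to K$.

Suppose there were infinitely many finite fields receiving no homomorphism from $R$.  Such a homomorphism is a solution to a fixed finite system of polynomial equations over $\ZZ$, so a nonprincipal ultraproduct of these fields would receive none either.  But this ultraproduct is pseudo-algebraically closed \cite{ax}, and hence large.  So only finitely many finite fields are excluded.

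Finally, suppose $g=e=0$.  The curve has a rational point, so it is $\PP^1$, and $V$ is a sum of line bundles.  If $V$ were not trivial, it would have summands $\Oo(i)$ and $\Oo(j)$ with $i\geq j+2$.  A nonzero map $\Oo(j)\to\Oo(i)\otimes\omega$ would then be a Higgs field of square zero, contradicting firmness.
\end{proof}

\begin{remark}
Theorem~\ref{t:split} also has a consequence over an arbitrary field $K$: the arithmetic and geometric monodromy groups of every Schubert problem agree.  Indeed, the absolute Galois group of $K\ls{q}\ls{\eps}\ls{\tau}$ surjects onto that of $K$.  Its image in the fundamental group of the stack of firm flagged bundles over $K$, together with the geometric fundamental group, therefore generates the whole group; and by the theorem, this image acts trivially on the solutions.
\end{remark}

\end{document}
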